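\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\title{Rank reduction in Donaldson--Thomas theory\\ for Calabi--Yau four-folds}
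\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective Calabi--Yau four-fold with holonomy $SU(4)$ whose moduli stack of complexes is oriented. We prove that the Donaldson--Thomas invariants of Gieseker semistable sheaves of every positive rank, with arbitrary insertions, are determined by the virtual cycles of the Hilbert schemes of surfaces, curves and points in $X$. The same holds for three-dimensional sheaves, and their invariants in turn determine those of every positive rank. For the proof we construct compact moduli spaces, virtual cycles and a wall-crossing formula for tilt semistable complexes on $X$.
\end{abstract}

\section{Introduction}

Donaldson and Thomas \cite{DT} proposed counting bundles on a Calabi--Yau four-fold as a complex version of Donaldson theory. Cao \cite{C} and Cao--Leung \cite{CL} defined these $DT_4$ invariants under assumptions on the moduli space. Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT} constructed the virtual cycle in general.

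In lower dimensions, the main structural fact about such theories is that they reduce to rank one. For four-manifolds this is Witten's conjecture, and for algebraic surfaces it is Mochizuki's formula \cite{M}. For Calabi--Yau three-folds it is the theorem of Feyzbakhsh and Thomas \cite{FT0,FT1}, recently made unconditional by Li, Liu, Perry and Zhao \cite{LLPZ}. In this paper we prove the reduction for Calabi--Yau four-folds. The rank one theory is then the surface counting theory of Bae, Kool and Park \cite{BKP}.

\medskip\noindent\textbf{Notation and convention}.
Throughout, $X$ is a smooth complex projective four-fold which is simply connected, with $K_X\cong\cO_X$ and $H^2(\cO_X)=0$. Equivalently, $Hol(X)=SU(4)$. We fix a very ample line bundle $\cO(1)$ with first Chern class $H$. Homology has rational coefficients.

We write $\fM$ for the stack of perfect complexes on $X$, and $\fM_\alpha$ for the part with Chern character $\alpha$. As always in $DT_4$ theory, we assume that $\fM$ is orientable and fix an orientation. By Joyce--Upmeier \cite{JU} one exists if $H^3(X,\mathbb{Z})=0$, for instance for complete intersections.

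The $DT_4$ virtual cycle of the Gieseker moduli space with Chern character $v$ defines an element $z_v$ of Joyce's Lie algebra $\LL$, a subquotient of $H_*(\fM)$. When there are strictly semistable sheaves, $z_v$ is the generalized class of Bojko, Kuhn, Liu and Thimm \cite{BKLT}. The $DT_4$ invariants are the pairings of $z_v$ with tautological classes. If $v$ has rank one, the moduli space is a Hilbert scheme of subschemes of dimension at most two. The rigid objects $\cO(n)$ and $\cO(n)[1]$ give point classes $\be_n,\bff_n\in\LL$, which carry no enumerative information.

\begin{theorem}\label{main}
Let $v$ be the Chern character of a sheaf of positive rank or of dimension three. There is a Lie polynomial $F$ with rational coefficients such that
\[
z_v=F(z_{\alpha_1},\dots,z_{\alpha_k},\bff_{n_1},\dots,\bff_{n_l}),
\]
where all $\alpha_i$ have rank one.

The formula is universal in the following sense. Given finitely many such polarized four-folds with identified data $(H^{even}(X,\mathbb{Q}),\int_X,H,\mathrm{td}_X,v)$, the same $F$, $\alpha_i$ and $n_j$ work for all of them.
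\end{theorem}

\begin{theorem}\label{main0}
If $v$ has positive rank, then $z_v$ is also a universal Lie polynomial in the classes $\be_n,\bff_n$ and the classes $z_w$ of three-dimensional sheaves.
\end{theorem}

\begin{remark} ${}$\\
1. By Grothendieck--Riemann--Roch, the descendent integrals of a bracket are bilinear expressions in those of its entries. Suppose that the orientation signs in (\ref{bracket}) depend only on Chern characters, as for the orientations of \cite{JU} when $H^*(X,\mathbb{Z})$ is torsion-free. Then Theorem \ref{main} expresses the $\mu$-map invariants of \cite{C}, in every positive rank and for every polarization, as polynomials in descendent integrals over Hilbert schemes.\\
2. The polynomial $F$ is produced by a finite recursion. We do not have a closed formula in general, and we make no claim about sheaves of dimension at most two.
\end{remark}

The strategy is that of \cite{FT0,FT1}. One combines $v$ with a line bundle of large degree and follows the new class in tilt stability. A Bogomolov--Gieseker inequality, here the one of \cite{LLPZ}, empties the moduli space below the wall on which $v$ splits off. On a four-fold three further things are needed:
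\begin{center}(1) virtual cycles on walls,\quad (2) compactness,\quad (3) inversion of a bracket.\end{center}

On three-folds, (1) and (2) are avoided by using weighted Euler characteristics, which have no $DT_4$ analogue. The $DT_4$ wall-crossing of \cite{BKLT} requires an exact functor to vector spaces, and the usual functor $H^0(E(m))$ is not exact on a tilted heart. We construct a replacement, and use it to prove semistable reduction. As for (3), wall-crossing determines only $[\bff_{-n},z_v]$, which is no longer a numerical multiple of the invariant we want. We recover $z_v$ from an action of $\mathfrak{sl}_2$.

\medskip\noindent\textbf{Content of the paper}.
Section 2 recalls the Lie algebra and the virtual cycles, and solves (3). Section 3 proves boundedness and two vanishing results for tilt semistable objects. Section 4 constructs the compact moduli spaces, and Section 5 the wall-crossing formula. The theorems are proved in Section 6. The last section works out the first step of the recursion.

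\section{The Lie algebra of $DT_4$ classes}

\subsection{The bracket and its inversion}

Let $\Phi:\fM\times\fM\to\fM$ be the direct sum, and let $T$ be the degree two operator on $H_*(\fM)$ given by the action of $B\mathbb{G}_m$. Let $\Theta$ be the complex on $\fM\times\fM$ with fibres $R\Hom(E_1,E_2)^\vee$. Put
\[
\LL=\bigoplus_{\chi(\alpha,\alpha)\ \mathrm{even}}\LL_\alpha,\qquad
\LL_\alpha=H_{2-\chi(\alpha,\alpha)}(\fM_\alpha)/\mathrm{im}\,T .
\]
This is a Lie algebra \cite{GJT}. For $x\in\LL_\alpha$ and $y\in\LL_{\alpha'}$ the bracket is
\begin{equation}\label{bracket}
[x,y]=\mathrm{Res}_z\ \varepsilon\, z^{\chi(\alpha,\alpha')}\,\Phi_*(e^{zT}\otimes1)\big((x\boxtimes y)\cap c_{1/z}(\Theta)\big),
\end{equation}
where the locally constant sign $\varepsilon$ compares orientations under $\Phi$. For the classes of our moduli spaces, $H_*(\fM_\alpha)/\mathrm{im}\,T$ is the homology of the rigidification $\fM_\alpha^{pl}$, in which scalar automorphisms are removed. Virtual cycles with $\chi(\alpha,\alpha)$ odd are zero by convention.

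\begin{lemma}\label{sl2}
Let $\fh\subset\LL$ be a Lie subalgebra containing $\be_n$ and $\bff_n$, and let $x\in\LL_\alpha$. Suppose that either $\chi(\cO(n),\alpha)<0$ and $[\be_n,x]\in\fh$, or $\chi(\cO(n),\alpha)>0$ and $[\bff_n,x]\in\fh$. Then $x\in\fh$.
\end{lemma}

\begin{proof}
Put $S=\cO(n)$. Since $\chi(S,S[1])=-2$, formula (\ref{bracket}) shows that $[\be_n,\bff_n]$ is, up to sign, the class of the family $(S\boxtimes\cO_{\mathbb{P}^1}(1))\oplus S[1]$ over $\mathbb{P}^1$. This family lies in the component of the zero object. On $\mathbb{P}^1\times\fM_\alpha$ we have
\[
c_{1/z}(\Theta)=1+[pt]\big(\chi(S,\alpha)z^{-1}+O(z^{-2})\big).
\]
The term $1$ gives no residue in (\ref{bracket}). The other term leaves the point class of the zero object in the first factor. That class is killed by $T$ and is the unit for $\Phi_*$. Hence $[\be_n,\bff_n]$ acts on every $\LL_\alpha$ as $\varsigma\chi(S,\alpha)$, for one sign $\varsigma$. This sign is computed in the category generated by the spherical object $S$, so it does not depend on $X$.

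Thus $e=\ad\be_n$ and $f=\varsigma\ad\bff_n$ generate an action of $\mathfrak{sl}_2$ in which $\LL_\alpha$ has weight $\chi(S,\alpha)$. Both are locally nilpotent, because $\LL_{\alpha+k\ch S}$ lies in negative homological degree for $|k|\gg0$. So $\LL$ is a sum of finite-dimensional representations. We claim that every $x$ of weight $-m<0$ satisfies
\begin{equation}\label{inversion}
x=\sum_{k\geq1}\frac{(-1)^{k-1}}{(k!)^2}\,f^ke^kx .
\end{equation}
In the irreducible representation of highest weight $m+2j$, the operator $(-1)^kf^ke^k$ acts on weight $-m$ by the product of rising factorials $(j+1)_k(-m-j)_k$. By the Chu--Vandermonde identity,
\[
\sum_{k\ge0}\frac{(j+1)_k(-m-j)_k}{(k!)^2}=\frac{(-j)_{m+j}}{(m+j)!}=0 .
\]
This proves (\ref{inversion}) and the first case. For the second, exchange $e$ and $f$.
\end{proof}

\subsection{Virtual cycles on framed spaces}

We use the CY4 pullback classes of \cite[\S2]{BKLT}, which build on \cite{OT,P}. Their flag pushforward formula, localization formula and comparison of fixed loci take the following form in homology.

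\begin{theorem}[\cite{BKLT}]\label{vir}
Let $\fS\subset\fM_\alpha$ be an open substack of finite type whose objects have no negative self-extensions, with $\chi(\alpha,\alpha)$ even. Let $N$ be a proper algebraic space with the resolution property, and let $\pi:N\to\fS^{pl}$ be smooth. There is a class $[N]^{vir}$ of degree $2-\chi(\alpha,\alpha)+2\dim\pi$ with the following properties.

$(1)$ If $\pi$ is an open immersion, it is the Oh--Thomas class. If $\rho:N'\to N$ is a bundle of complete flags in rank $d$, then $\rho_*(c_{top}(T_\rho)\cap[N']^{vir})=d!\,[N]^{vir}$.

$(2)$ If $\mathbb{G}_m$ acts on $N$ over $\fS^{pl}$, with the equivariant resolution property, then virtual localization holds. A fixed Cartier divisor $D$ which is smooth over $\fS^{pl}$ contributes $[D]^{vir}/e(N_{D/N})$. Consider a fixed component $N_1\times N_2$ on which the objects split as $E_1\oplus E_2$ with weights $1,0$, where $N_i$ is smooth over the stack of the objects $E_i$. It contributes
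\[
\varepsilon\,([N_1]^{vir}\boxtimes[N_2]^{vir})\cap\frac{z^{\chi(E_1,E_2)}c_{1/z}(\Theta)}{e(T_\pi^{mov})}.
\]
\end{theorem}

If both $\chi(E_i,E_i)$ are odd, the last contribution is zero, in agreement with our convention. Indeed, multiplying the first obstruction theory by $-1$ preserves the cone and reverses the orientation.

We also recall how $z_v$ is defined in \cite{BKLT}. For $m\gg0$, consider semistable sheaves $E$ together with a line in $H^0(E(m))$ that lies in no proper subsheaf with the same reduced Hilbert polynomial. Let $N^{JS}_v$ be the space of these Joyce--Song pairs. Then
\begin{equation}\label{JS}
\frac{1}{\chi(v(m))}\,\pi_*\big(c_{top}(T_\pi)\cap[N_v^{JS}]^{vir}\big)=z_v+\cdots .
\end{equation}
The omitted terms form a universal Lie polynomial in classes $z_u$ with the same reduced Hilbert polynomial and smaller multiplicity.

\section{Tilt semistable objects on four-folds}

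\subsection{Semistability on an interval}

Put $v_i(E)=H^{4-i}\ch_i(E)/H^4$ and $\kappa=1/H^4$, so that $v_1\in\kappa\mathbb{Z}$ and $2v_2\in\kappa\mathbb{Z}$. We call $(v_0,v_1,v_2)$ the \emph{truncated class}, and put $\Delta=v_1^2-2v_0v_2\in\kappa^2\mathbb{Z}$. Let $\Coh^b$ be the tilt of $\Coh(X)$ at slope $v_1/v_0=b$. For $w>b^2/2$, tilt stability \cite{BMT} on $\Coh^b$ is defined by the slope
\[
\nu_{b,w}=(v_2-wv_0)/(v_1-bv_0).
\]

We index the lines in the $(b,w)$-plane by intervals $\ell=(s,t)$, with length $L=t-s$ and midpoint $\beta$. An object is \emph{$\ell$-semistable} if it lies in $\Coh^b$ and is $\nu_{b,w}$-semistable of slope $\beta$, where $b\in\ell$ and $w=\beta b-st/2$. This does not depend on $b$. Such objects satisfy
\[
\theta_\ell:=v_2-\beta v_1+\tfrac{st}{2}v_0=0 .
\]
Together with $0$ they form an extension-closed category $\cS_\ell$, and $\cS_\ell(v)$ denotes those of Chern character $v$. A subobject $A\subset E$ is \emph{strict} if $A$ and $E/A$ lie in $\cS_\ell$. A class $u\ne0$ is a \emph{factor} of $v$ on $\ell$ if $\cS_\ell(u)$ and $\cS_\ell(v-u)$ are non-empty. It is \emph{proper} if $u\neq v$.

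The following facts are standard in every dimension; see \cite[Lemma 2.7, Appendix B]{BMS} and \cite[\S2]{LLPZ}.

\medskip\noindent
(T1) For $0\neq E\in\cS_\ell$ there are $p,q\geq0$, not both zero, with
\[
(v_0,v_1,v_2)=p\,(1,t,t^2/2)-q\,(1,s,s^2/2).
\]
They are additive, and
\[
v_0=p-q,\qquad qL=v_1-tv_0,\qquad \Delta=pqL^2,\qquad M:=v_1-\beta v_0=(p+q)L/2 .
\]
Moreover $\mu_{max}(\cH^{-1}E)\le s$ and $\mu_{min}(\cH^0E)\geq t$. Hence $\rk\cH^{-1}(E)\le q$.

\smallskip\noindent
(T2) The intervals on which a fixed truncated class has this form are nested and indexed by $L$. As $L$ grows, $q$ and $qL$ do not increase when $v_0\ge0$, and $q$ does not increase when $v_0<0$. Semistable objects and their strict subobjects are constant away from a set of \emph{walls}, which is bounded and locally finite in $L>0$. There are no walls if $\Delta=0$.

Let $\ell_+$ and $\ell_-$ be slightly larger and slightly smaller than $\ell$. Then $\cS_{\ell_-}(v)$ consists of the objects of $\cS_\ell(v)$ with no strict subobject of larger $v_0/M$. Likewise $\cS_{\ell_+}(v)$ consists of those with none of smaller $v_0/M$. An object which fails either condition is an extension of two objects of $\cS_\ell$ with smaller $\Delta$.

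\smallskip\noindent
(T3) Let $L\gg0$. If $v_0\geq0$, then $\cS_\ell(v)$ consists of the pure sheaves whose Gieseker Harder--Narasimhan factors have proportional truncated classes. If $v_0=-1$, it consists of the objects such that $\cH^{-1}$ is a line bundle, $\dim\cH^0\le2$, and no non-zero subobject is a sheaf of dimension $\le2$.

\smallskip\noindent
(T4) The kernel and image of a morphism $E\to E'$ in $\cS_\ell$ lie in $\cS_\ell$. The image has a \emph{saturation}, which is a strict subobject of $E'$ containing it with quotient a sheaf of dimension $\le1$. To see this, take the Harder--Narasimhan filtration of the cokernel.

\subsection{Boundedness}

The induction below follows the one used by Piyaratne and Toda \cite{PT} on three-folds.

\begin{proposition}\label{bounded}
Consider all objects with a fixed truncated class which are semistable on some interval with $q<2$. Then $v_3$ is bounded above on them. For each $c$, those with $v_3,v_4\geq c$ form a bounded family.
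\end{proposition}

In particular $v_4$ is bounded above wherever $v_3$ is bounded below. Hence a class with $q<2$ has finitely many factors on $\ell$.

\begin{proof}
First let $L\gg0$. For $v_0\geq0$ we have slope semistable pure sheaves, and the second statement is \cite[Theorem 4.4]{La}. By the same theorem their $S_2$ hulls form a bounded family, where in rank zero we may assume $v_3\ge0$. Grothendieck's lemma \cite[1.7.9]{HL}, applied to the quotient of the hull by the sheaf, then bounds $v_3$ above.

The only other possibility is $v_0=-1$. Put $B=\cH^{-1}(E)$ and $Q=\cH^0(E)$. Since $v_2(Q)=v_2(E)+v_2(B)\geq0$, the Hodge index theorem leaves finitely many $B$. So $Q$ has bounded multiplicity. A subsheaf of $Q$ of dimension $\le1$ would lift to $E$, so $Q$ is zero or pure of dimension two. It is therefore a sheaf on a complete intersection surface $Z$ of bounded degrees. The extension class lies in
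\begin{equation}\label{rankminus}
\Ext^2(Q,B)=\Hom\big(Q,\mathcal{E}xt^2(\cO_Z,B)\big),
\end{equation}
and the condition in (T3) says exactly that this map is injective. Its target lies in a bounded family. Thus the maximal slope of $Q$ is bounded above, and both statements follow from \cite[Theorem 4.4]{La}.

Now use induction on $\Delta$, and decrease $L$ through the finitely many walls with $q<2$. By (T2), new objects appear only on a wall. They are extensions of two objects with smaller $\Delta$, with $q<2$, and with truncated classes in a finite set. The upper bounds for $v_3$ add. If $v_3$ of the extension is bounded below, so is $v_3$ of each piece, and then $v_4$ of each piece is bounded above. So a lower bound for $v_4$ of the extension gives one for each piece.
\end{proof}

\subsection{The third Chern character}

For $E\in\cS_\ell$ define the additive quantity
\[
\gamma(E)=\frac{pt^3-qs^3}{6}-v_3(E)=\frac{ML^2}{24}-v_3(e^{-\beta H}\ch E).
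\]
Theorem 1.1 of \cite{LLPZ}, with $B=\beta H$ and $\alpha=L/2$, gives the following.

\begin{theorem}[Li--Liu--Perry--Zhao]\label{BG}
There is a constant $C=C(X,H)$ such that $\gamma(E)\geq-C\sqrt{\Delta(E)}$ for every interval $\ell$ and every $E\in\cS_\ell$.
\end{theorem}

We need a sharper form for $q<1$. Fix a class, vary its interval, and put $h=pq/(p+q)$. From $M^2=\Delta+v_0^2L^2/4$, $dM=-v_0\,d\beta$ and $v_2(e^{-\beta H}\ch E)=v_0L^2/8$ we get $d\gamma=\frac{L}{12}(M\,dL-L\,dM)$. Since $p-q$ and $pqL^2$ are constant, it follows that
\begin{equation}\label{dgamma}
\frac{d\gamma}{dL}=\frac{hL^2}{6},\qquad L\frac{dq}{dL}=-2h .
\end{equation}
So the function $\Psi=\gamma-L^3q(1-q)/24$ satisfies
\begin{equation}\label{dPsi}
\frac{d\Psi}{dL}=L^2\Big(\frac{h(3-2q)}{12}-\frac{q(1-q)}{8}\Big).
\end{equation}

\begin{lemma}\label{sharp}
Every $E\in\cS_\ell$ satisfies $\Psi(E)\geq-C\sqrt{\Delta(E)}$.
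\end{lemma}

\begin{proof}
For $q=0$ or $q\geq1$ this follows from Theorem \ref{BG}. For $0<q<1$ we use induction on $\Delta$, as in \cite{BMS}. Here $v_0\ge0$, so $h\geq q/2$ and (\ref{dPsi}) is non-negative. We may therefore shrink $\ell$ as long as $E$ stays semistable and $q\le1$. If we reach $q=1$, we are done. Otherwise $E$ becomes an extension of two semistable objects with smaller $\Delta$. We conclude because $\gamma$ is additive, $q(1-q)$ is subadditive, and $\sqrt{\Delta}=L\sqrt{pq}$ is superadditive.
\end{proof}

\subsection{Two vanishing results}

These results locate the wall below which the moduli space is empty. They play the role of the Joyce--Song wall in \cite{FT0,FT1}. All estimates are for $n\to\infty$.

\begin{proposition}\label{emptyA}
Let $v_0(v)>0$, and let $\ell=(-n,t)$ be the interval with $\theta_\ell(v)=0$. For $n\gg0$ there is no $\ell_-$-semistable object of class $v-\ch\cO(-n)$.
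\end{proposition}

\begin{proof}
Consider objects $G\in\cS_{(s,t)}$ given for infinitely many $n$, and put $u=\ch G+\ch\cO(-n)$. Call such a sequence \emph{bad} if
\[
v_0(u),\,v_1(u),\,v_2(u),\,t=O(1),\qquad v_3(u)\geq-O(1),\qquad 0<s+n=O(1/n).
\]
If the proposition fails, there is a bad sequence. For any bad sequence, $\theta(G)=0$ reads
\begin{equation}\label{theta}
v_2(u)-\tfrac t2v_1(u)-\tfrac s2\big(v_1(u)-tv_0(u)\big)=\tfrac12(n+s)(n+t)=O(1).
\end{equation}
So $v_1(u)-tv_0(u)=O(1/n)$, and
\[
qL=v_1(u)-tv_0(u)+t+n=L+O(1/n).
\]
Thus $q=1+O(n^{-2})$, and in particular $v_0(u)\geq0$. Choose a bad sequence with $v_0(u)$ constant and minimal.

Suppose $v_0(u)=0$. Then $v_1(u)=0$ for large $n$, and (\ref{theta}) gives $v_2(u)>0$, so $v_2(u)\ge\kappa/2$. The object $G(n)$ has bounded truncated class $(-1,0,v_2(u))$. But $v_3(G(n))=v_3(u)+nv_2(u)$ tends to infinity, contradicting Proposition \ref{bounded}.

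Suppose $v_0(u)\geq1$. Since $-qs^3=n^3+O(n)$, we have
\[
\gamma(G)=-v_3(u)+O(n)\le O(n).
\]
Also $\sqrt{\Delta(G)}=O(n)$ and $h\geq q/2$. By (\ref{dgamma}) and Theorem \ref{BG}, $G$ stays semistable only while $L$ decreases by $O(1/n)$. On the last such interval the sequence is still bad, and $G$ is an extension of non-zero semistable objects $G_1,G_2$, in some order. Lemma \ref{sharp} for $G_1$ and $G_2$ gives
\[
\frac{L^3}{24}\big(q(1-q)+2q_1q_2\big)\le\gamma(G)+C\sqrt{\Delta(G)}\le O(n).
\]
So we may assume $q_1=O(n^{-2})$. Then $v_0(G_1)\geq0$. Rank zero would give $0<v_1(G_1)=q_1L<\kappa$, so $v_0(G_1)\geq1$.

The truncated class of $G_1$ is bounded by (T1), so $v_3(G_1)\le O(1)$ by Proposition \ref{bounded}. Hence $G_2$ is a bad sequence with smaller $v_0(u)$, a contradiction.
\end{proof}

\begin{proposition}\label{emptyB}
Let $v_0(v)=0$ and $v_1(v)>0$, and let $\ell=(s,n)$ be the interval with $\theta_\ell(v)=0$. For $n\gg0$ there is no $\ell_-$-semistable object of class $v+\ch\cO(n)$.
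\end{proposition}

\begin{proof}
Now put $u=\ch G-\ch\cO(n)$, and call a sequence $G\in\cS_{(s,t)}$ bad if $v_0(u)=0$ and
\[
v_1(u),\,v_2(u),\,\beta=O(1),\qquad v_3(u)\geq-O(1),\qquad 0<n-t=O(1/n).
\]
Put $k=v_1(u)$. Then $qL=k+n-t$, so $k\geq0$. Choose a bad sequence with $k$ constant and minimal.

Suppose $k=0$. Then $\theta(G)=0$ gives $v_2(u)=-(n-s)(n-t)/2<0$. The object $G(-n)$ has bounded truncated class, while $v_3(G(-n))=v_3(u)-nv_2(u)$ tends to infinity. This contradicts Proposition \ref{bounded}.

Suppose $k>0$. Since $p=1+q$, we have
\[
\gamma(G)=-v_3(u)+\frac{t^3-n^3}{6}+\frac{qL}{6}\Big(\frac{L^2}{4}+3\beta^2\Big),
\]
and therefore $\Psi(G)\le O(n)$. While $L\ge n$ we have $q=O(1/n)$, and (\ref{dPsi}) equals $qL^2(\frac18+O(q))\geq kn/9$. By Lemma \ref{sharp}, $G$ stays semistable only while $L$ decreases by $O(1)$. Meanwhile $qL=\Delta/(pL)$, and hence $t$, changes by $O(1/n)$.

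So the sequence is still bad on the last such interval. There $G$ is an extension of semistable objects $G_1,G_2$, in some order. As $q<1$, their ranks are $0$ and $1$. The truncated class $(0,q_1L,\beta q_1L)$ of $G_1$ is bounded, so $v_3(G_1)\le O(1)$. Hence $G_2$ is a bad sequence with smaller $k$, a contradiction.
\end{proof}

\section{Compact moduli spaces of tilt semistable objects}

In this section we fix a class $v$ and an interval $\ell$ with $q<2$. The objects of $\cS_\ell$ whose class is a factor of $v$ form a bounded family $\mathcal{B}$.

\subsection{Framing bundles}

\begin{definition}
A \emph{framing} for $(v,\ell)$ is a vector bundle $P$ with the following properties for all $E\in\mathcal{B}$. We have $\Ext^i(P,E)=0$ for $i\neq0$, the space $V(E)=\Hom(P,E)$ is non-zero, and $V(E)\otimes P\to\cH^0(E)$ is surjective.
\end{definition}

For sheaves one can take $P=\cO(-m)$. In general $P$ must see $\cH^{-1}(E)$ only through $\Ext^1$, and $\cH^0(E)$ only through $\Hom$. We use the Kronecker modules of \'Alvarez-C\'onsul and King \cite{ACK}.

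\begin{lemma}\label{framing}
Framings exist.
\end{lemma}

\begin{proof}
Fix a rational $b\in\ell$. Let $\mathcal{B}^-$ consist of the sheaves $\cH^{-1}(E)$. Let $\mathcal{B}^+$ consist of the sheaves $\cH^0(E)$, the skyscrapers $\cO_x$, and the kernels of surjections $\cH^0(E)\to\cO_x$. These families are bounded, with $\mu_{max}\le s$ on $\mathcal{B}^-$ and $\mu_{min}\geq t$ on $\mathcal{B}^+$.

Take $m_0\gg0$ and put $c=H^4(m_0+b)^4/24$. The Le Potier--Simpson estimate and Grothendieck's lemma give the following, as in the proof of \cite[Theorem 4.4.1]{HL}.
\begin{itemize}
\item If $0\neq F'\subset F\in\mathcal{B}^-$, then $h^0(F'(m_0))<c\rk F'$.
\item If $F''\ne0$ is a quotient of $F\in\mathcal{B}^+$, then the image of $H^0(F(m_0))$ in $H^0(F''(m_0))$ has dimension greater than $c\rk F''$.
\end{itemize}

Take $m_1\gg m_0$, and put $W=H^0(\cO(m_1-m_0))$ and $\tau=((m_0+b)/m_1)^4$. Attach to $F$ the Kronecker module $U_0\otimes W\to U_1$, where $U_i=H^0(F(m_i))$. The subsheaves $F'$ generated by subspaces $U_0'\subset U_0$ form a bounded family. So $WU_0'=H^0(F'(m_1))$, and $\tau h^0(F'(m_1))$ is as close to $c\rk F'$ as we like. The same estimate holds for $F/F'$. Hence
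\begin{equation}\label{kron}
\dim U_0'<\tau\dim U_1',\qquad \dim U_0''>\tau\dim U_1''
\end{equation}
for non-zero submodules $U'$ when $F\in\mathcal{B}^-$, and for non-zero quotient modules $U''$ when $F\in\mathcal{B}^+$.

Let $a_1=\tau a_0$ with $a_0$ large and divisible, and let $\varphi:\cO(-m_1)^{a_1}\to\cO(-m_0)^{a_0}$ be general. We claim that the induced map $U_0^{a_0}\to U_1^{a_1}$ is injective for \emph{all} $F\in\mathcal{B}^-$.

Let $x\in U_0^{a_0}$ be a vector whose components span $U_0'\ne0$. Then $\varphi(x)=0$ imposes $a_1\dim WU_0'$ independent linear conditions on $\varphi$. The triples $(F,U_0',x)$ depend on at most $a_0\dim U_0'+D$ parameters, where $D$ is independent of $a_0$. By (\ref{kron}) there are more conditions than parameters for large $a_0$, which proves the claim. The same count for the dual modules shows that the map is surjective for all $F\in\mathcal{B}^+$.

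Taking $F=\cO_x$, we see that $\varphi$ is injective on fibres. So $P=\mathrm{coker}\,\varphi$ is locally free, and $R\Hom(P,F)=[U_0^{a_0}\to U_1^{a_1}]$. For $F\neq0$ this complex is non-zero by (\ref{kron}). It is concentrated in degree $1$ on $\mathcal{B}^-$ and in degree $0$ on $\mathcal{B}^+$. This gives the first two properties. Finally, every surjection $\cH^0(E)\to\cO_x$ induces a surjection $V(E)\to\Hom(P,\cO_x)$, which gives the third.
\end{proof}

\subsection{Semistable reduction}

Fix a framing and a real number $\lambda$. A \emph{filtered object} is an $E\in\mathcal{B}$ with a decreasing, left-continuous filtration $F^x$ of $V(E)$, indexed by $x>0$. We require $F^x=V(E)$ for small $x$ and $F^x=0$ for large $x$. Strict subobjects and their quotients inherit filtrations. Put
\[
\wt(E)=\int_0^\infty\dim F^x\,dx+\lambda v_0(E),\qquad \sigma(E)=\wt(E)/M(E).
\]
The weight is additive on strict exact sequences. Let $\sigma_{max}(E)$ be the largest slope of a non-zero strict subobject.

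\begin{lemma}\label{schur}
Let $f:E\to E'$ preserve filtrations, and let $I$ be the saturation of its image. Then
\[
M(E)=M(\ker f)+M(I),\qquad \wt(E)\le\wt(\ker f)+\wt(I).
\]
If equality holds, $E/\ker f\to I$ is an isomorphism of filtered objects.
\end{lemma}

\begin{proof}
The cokernel of $E/\ker f\to I$ is a sheaf $Q$ of dimension $\le1$. So the two objects have the same truncated class, and $V(E/\ker f)\to V(I)$ is a filtered injection. This gives the first two statements. If the weights agree, this injection is a filtered isomorphism. Then the surjection $V(I)\otimes P\to\cH^0(I)\to Q$ is zero, so $Q=0$.
\end{proof}

Let $R=\mathbb{C}[[\varpi]]$, with fraction field $K$. A \emph{model} is a perfect complex on $X_R$ whose special fibre $E_0$ and geometric generic fibre $E_{\bar K}$ lie in $\cS_\ell$. A filtration of $V(E_K)$ extends uniquely to a filtration of the lattice $V(E)$ by direct summands. The next lemma adapts Langton's algorithm; compare \cite[2.B]{HL} and \cite{AP}.

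\begin{lemma}\label{langton}
If a filtered object $E_K$ has a model, then it has one with $\sigma_{max}(E_0)\le\sigma_{max}(E_{\bar K})$.
\end{lemma}

\begin{proof}
Choose a strict subobject $A\subset E_0$ with $(\sigma(A),M(A))$ lexicographically maximal, and put $Q=E_0/A$. All non-zero strict subobjects of $Q$ have slope less than $\sigma(A)$.

Suppose $\sigma(A)>\sigma_{max}(E_{\bar K})$, and let $E'$ be the fibre of $E\to Q$. This is a model, with a strict exact sequence of filtered objects $Q\to E_0'\to A$. Choose $A'\subset E_0'$ in the same way. Apply Lemma \ref{schur} to $f:A'\to A$ and to $\ker f\to Q$. We get $\sigma(A')\le\sigma(A)$. If the slopes are equal, then $\ker f=0$ and $M(A')\le M(A)$. If also $M(A')=M(A)$, then $f$ is a filtered isomorphism.

The pairs $(\sigma,M)$ take finitely many values. So if the process does not stop, we get models $\cdots\to E^{(2)}\to E^{(1)}$ for which all the maps $A^{(k+1)}\to A^{(k)}$ are filtered isomorphisms. The inverse system of special fibres is then essentially constant, with value $A=A^{(1)}$. By induction on $j$, the system $E^{(k)}\otimes^L R/\varpi^j$ is essentially constant too.

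By Grothendieck existence for complexes \cite[3.6.1]{Li}, the limits define a perfect complex $\tilde A$ on $X_R$, with a map $\tilde A\to E^{(1)}$ reducing to $A\subset E_0^{(1)}$. Lying in $\Coh^b$ is an open condition \cite[Appendix]{AB}. So $\tilde A_{\bar K}$ is a subobject of $E_{\bar K}$ with the same class as $A$.

The intersection of the lattices $F^xV(E^{(k)})$ lies in $V(\tilde A)$ and has rank $\dim F^xV(A)$. Hence the saturation of $\tilde A_{\bar K}$ has slope at least $\sigma(A)$, a contradiction.
\end{proof}

\begin{proposition}\label{stack}
$(1)$ Every object of $\cS_\ell(v)$ over $\bar K$ has a model over a finite extension of $R$.

$(2)$ The objects of $\cS_\ell(v)$ form an open substack $\fS\subset\fM$ of finite type.

$(3)$ The stack $\fS$ is the quotient of a quasi-projective scheme by a linear algebraic group acting linearly.
\end{proposition}

\begin{proof}
$(1)$ If two objects have models, so does any extension of them, since we can multiply the extension class by a power of $\varpi$.

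First let $L\gg0$. For $v_0\geq0$, use (T3) and semistable reduction for Gieseker stability. For $v_0=-1$, use (\ref{rankminus}). Choose an $R$-flat complete intersection surface $Z$ containing the scheme-theoretic support of $Q_K$, and intersect $Q_K$ with $\mathcal{E}xt^2(\cO_Z,B)$. The resulting inclusion stays injective on the special fibre.

Now use induction on $\Delta$ and decrease $L$. By (T2) and the remark on extensions, the statement passes from $\ell_+$ to a wall $\ell$. To pass from $\ell$ to $\ell_-$, apply Lemma \ref{langton} with a one-step filtration and $\lambda\gg0$.

$(2)$ The locus is bounded. It is constructible for $L\gg0$ by (T3). At each wall we add or remove the images of finitely many stacks of extensions, so it is constructible by the same induction. It remains to prove that it is stable under generization.

Let $E$ be a complex over $R$ with $E_0\in\cS_\ell(v)$. Choose a rational $b\in\ell$ close to $t$, so that $E_{\bar K}\in\Coh^b$. A subsheaf of $E_{\bar K}$ of dimension $\le1$ would extend flatly and, by semicontinuity, map non-trivially to $E_0$. So there is none.

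If $E_{\bar K}$ is unstable, its last Harder--Narasimhan quotient $Q$ therefore has slope less than $\beta$. It is semistable on an interval $(s',t')\ni b$ with $s'<s$, and
\[
q(Q)(b-s')\le(v_1-bv_0)(Q)\le p(t-b)+q(b-s).
\]
Thus $q(Q)<2$, and $Q$ has a model by $(1)$. Semicontinuity gives $\Hom(E_0,Q_0)\ne0$, which is impossible because $Q_0$ is semistable of smaller slope.

$(3)$ The fibre $\mathcal{K}$ of $V(E)\otimes P\to E$ is a sheaf, and these sheaves are all $m$-regular for some $m$. Let $\mathfrak{T}$ be the stack of maps $\mathcal{K}\to V\otimes P$ with $\mathcal{K}$ $m$-regular, with the same numerical invariants, and with cone in $\fS$. By $(2)$ and the Quot construction, $\mathfrak{T}$ is a quotient of the required kind.

The cone defines a morphism $\mathfrak{T}\to\fS$ with affine diagonal, and we have constructed a section. The section is a base change of the diagonal, so it is affine. Hence $\fS$ is a quotient of the same kind.
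\end{proof}

\subsection{Moduli spaces of flagged objects}

Following Mochizuki \cite{M} and Joyce \cite{J}, we use flags to remove strictly semistable objects. Take framings $P_1,\dots,P_k$, and put $V_i=\Hom(P_i,-)$ and $d_i=\chi(P_i,v)$. A \emph{flagged object} is an $E\in\cS_\ell(v)$ with a complete flag $F_{i,1}\subset\dots\subset F_{i,d_i}$ in each $V_i(E)$.

A \emph{parameter} $\xi$ consists of these framings, a number $\lambda$, and weights $\delta_{i,1}>\dots>\delta_{i,d_i}>0$. It turns a flagged object into a filtered object for the framing $\bigoplus P_i$, with $F_{i,j}/F_{i,j-1}$ placed at $x=\delta_{i,j}$. The \emph{type} of a strict subobject $A$ is the set $J$ of indices $(i,j)$ at which $V_i(A)\cap F_{i,j}$ jumps. Thus
\[
\wt(A)=\sum_{(i,j)\in J}\delta_{i,j}+\lambda v_0(A).
\]
Stability and semistability are defined by comparing $\sigma$ on strict subobjects.

For a proper factor $u$ and a type $J$, put $x=M(u)/M(v)$. The equation $\sigma(u,J)=\sigma(v)$ is the hyperplane
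\begin{equation}\label{hyperplane}
(1-x)\sum_{J}\delta_{i,j}-x\sum_{J^c}\delta_{i,j}+\lambda\big(v_0(u)-xv_0(v)\big)=0 .
\end{equation}
Both $J$ and $J^c$ are non-empty. So the hyperplane determines $(J,M(u),v_0(u))$ up to passing to the complement. We call $\xi$ \emph{generic} if it lies on none of these finitely many hyperplanes.

\begin{theorem}\label{proper}
For generic $\xi$, the stable flagged objects form a proper algebraic space $N(v,\ell,\xi)$. It has the resolution property and is smooth over $\fS^{pl}$.
\end{theorem}

\begin{proof}
By Lemma \ref{schur}, there is no non-zero filtered map from a semistable object to one of smaller slope. A non-zero filtered map between stable objects of equal slope is an isomorphism. Also, any non-zero map between the generic fibres of two models can be scaled so that it extends with non-zero reduction.

For any $\xi$, the semistable locus is constructible. If a generic fibre is unstable, a strict subobject of maximal slope has a semistable model, by Proposition \ref{stack} and Lemma \ref{langton}. Its special fibre maps non-trivially to the given special fibre, which is therefore unstable. So semistability is open in the flag bundle over $\fS^{pl}$.

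For generic $\xi$, semistable objects are stable and have only scalar automorphisms. Two stable models of one object are isomorphic by the first paragraph, so $N$ is separated. Proposition \ref{stack}(1) and Lemma \ref{langton} give properness. Proposition \ref{stack}(3) gives the resolution property.
\end{proof}

\section{Virtual cycles and wall-crossing}

We continue to assume $q<2$. For generic $\xi$, Theorems \ref{vir} and \ref{proper} allow us to define
\[
I(v,\ell,\xi)=\frac{1}{d_1!\cdots d_k!}\,\pi_*\big(c_{top}(T_\pi)\cap[N(v,\ell,\xi)]^{vir}\big)\in\LL_v .
\]
By (T2), this equals $I(v,\ell_+,\xi)$ for $\lambda\ll0$, and $I(v,\ell_-,\xi)$ for $\lambda\gg0$. The next proof uses the master space method of \cite{M,J,BKLT}.

\begin{theorem}\label{wc}
Let $\xi$ lie on exactly one hyperplane $(\ref{hyperplane})$, of type $J=\bigsqcup J_i$. Let $\xi'$ and $\xi''$ be nearby parameters on its two sides, with subobjects of type $J$ destabilizing for $\xi'$. Then
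\[
I(v,\ell,\xi')-I(v,\ell,\xi'')=\pm\prod_i\binom{d_i}{|J_i|}^{-1}\sum_u\big[I(u,\ell,\xi|_J),\,I(v-u,\ell,\xi|_{J^c})\big].
\]
The sum is over the factors $u$ of type $J$ which define this hyperplane. The sign is a universal constant.
\end{theorem}

\begin{proof}
Let $\mathfrak{X}$ be the rigidified stack of $\xi$-semistable flagged objects. In this proof, a subobject means a proper non-zero strict subobject of equal slope. Each has type $J$ or $J^c$. The parameters $\xi|_J$ and $\xi|_{J^c}$ are generic, since otherwise $\xi$ would lie on a second hyperplane. So a strictly semistable object is an extension of two stable ones.

Choose $j\in J$ and $j'\in J^c$. Let $\mathcal{L}=\mathrm{gr}_j\otimes\mathrm{gr}_{j'}^{-1}$ be formed from the corresponding graded pieces of the flags. In the $\mathbb{P}^1$-bundle $\mathcal{L}\cup\{\infty\}$ over $\mathfrak{X}$, remove from the section $\infty$ the objects with a subobject of type $J$. Remove from the section $0$ those with a subobject of type $J^c$. Call the result $\mathbb{M}$.

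Only split objects have a stabilizer in $\mathfrak{X}$. It is $\mathbb{G}_m$, acting on $\mathcal{L}$ with weight one. So $\mathbb{M}$ is an algebraic space. Its two sections are $N(v,\ell,\xi')$ and $N(v,\ell,\xi'')$, which are proper. To prove that $\mathbb{M}$ is proper, it remains to consider a $K$-point $(E_K,y)$ with $0\neq y\in\mathcal{L}_K$.

Choose a semistable model. If $\mathrm{val}(y)<0$ and $E_0$ has a subobject of type $J$, modify along the quotient as in Lemma \ref{langton}. This multiplies the lattice $\mathrm{gr}_{j'}$ by $\varpi$ and fixes $\mathrm{gr}_j$, so it raises $\mathrm{val}(y)$ by one. The case $\mathrm{val}(y)>0$ is symmetric. After finitely many steps we have an $R$-point of $\mathbb{M}$.

Suppose that two non-isomorphic models $E,E'$ give $R$-points. Scale the identity to a map $f:E\to E'$ with $f_0\ne0$. By Lemma \ref{schur} and symmetry, we may assume that $\ker f_0$ has type $J$ and $\mathrm{im}f_0$ has type $J^c$. Then $f$ is a unit on $\mathrm{gr}_{j'}$ and a non-unit on $\mathrm{gr}_j$, so $\mathrm{val}_{E'}(y)>\mathrm{val}_E(y)$. But the definition of $\mathbb{M}$ forces $\mathrm{val}_E(y)\geq0\geq\mathrm{val}_{E'}(y)$. Hence $\mathbb{M}$ is proper.

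Let $\mathbb{G}_m$ scale $\mathcal{L}$. The equivariant resolution property follows from Proposition \ref{stack}(3). The fixed locus consists of the two sections and the loci of split objects
\[
N(u,\ell,\xi|_J)\times N(v-u,\ell,\xi|_{J^c}).
\]
Cap $[\mathbb{M}]^{vir}$ with the Euler class of the relative tangent bundle of the flags. Push forward to $\fM^{pl}$, apply Theorem \ref{vir}(2), and take the residue in $z$. The total residue is zero.

The two sections give the unnormalized invariants, with opposite signs. On a split locus, the moving part of the inserted Euler class cancels $e(T_\pi^{mov})$ exactly. Its fixed part is the product of the insertions for $u$ and $v-u$. What remains is (\ref{bracket}). Dividing by $\prod d_i!$ gives the formula.
\end{proof}

Fix a Lie subalgebra $\fh\subset\LL$ containing all $\be_n$ and $\bff_n$. We say that $v$ is \emph{good on $\ell$} if $I(v,\ell,\xi)\in\fh$ for all generic $\xi$. We say that $v$ is \emph{good} if this holds for $L\gg0$.

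\begin{corollary}\label{congruent}
$(1)$ Suppose that all proper factors of $v$ are good on $\ell$. Then $I(v,\ell,\xi)$ is independent of $\xi$ modulo $\fh$.

$(2)$ Let $u$ and $u'$ be classes of objects of $\cS_\ell$ with different ratios $v_0/M$. Suppose that all proper factors of $u+u'$ other than $u$ are good on $\ell$. Then
\[
I(u+u',\ell_+,\xi)-I(u+u',\ell_-,\xi)\equiv\pm[I(u',\ell,\xi_1),I(u,\ell,\xi_2)]\pmod\fh ,
\]
provided that $I(u',\ell,\xi_1)$ does not depend on $\xi_1$. Here $\xi$ is any generic parameter for $(u+u',\ell)$, and $\xi_2$ is any generic parameter for $(u,\ell)$.

$(3)$ Let $v_0(v)\ge0$ and $L\gg0$, and suppose that all proper factors of $v$ are good. Then $v$ is good if and only if $z_v\in\fh$.
\end{corollary}

\begin{proof}
$(1)$ For fixed framings, join two parameters by a general path and apply Theorem \ref{wc}. Adding framings with very small weights replaces $N$ by a flag bundle over it, and does not change $I$. So two lists of framings can be compared through their union.

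$(2)$ Fix general weights and let $\lambda$ run over $\mathbb{R}$. For each possible type $J$ of $u'$, the hyperplane (\ref{hyperplane}) is crossed exactly once, always in the same direction. The number of these types is the product of binomial coefficients in Theorem \ref{wc}. By $(1)$, the invariants of $u$ that occur are congruent modulo $\fh$. All other terms lie in $\fh$.

$(3)$ Take $P=\cO(-m)$ with $m\gg0$, and $\delta_j=1+\eta^j$ with $0<\eta\ll1$. Then $N$ is a flag bundle over $N^{JS}_v$, and $I$ is the left side of (\ref{JS}). Use $(1)$ and induction on the multiplicity.
\end{proof}

\section{Rank reduction}

\subsection{Intervals without negative rank factors}

Let $\lfloor s\rfloor$ be the largest element of $\kappa\mathbb{Z}$ that is at most $s$. Call $(v,\ell)$ \emph{safe} if $L\geq1$ and
\[
qL<t-\lfloor s\rfloor .
\]
Then $q<2$. A semistable object of rank $-1$ has slope $\mu\le s$, so it has $qL=t-\mu\geq t-\lfloor s\rfloor$. Hence a safe class of an object of $\cS_\ell$ has non-negative rank.

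\begin{lemma}\label{up}
Let $(v,\ell)$ be safe. Suppose that all classes $u$ with $0<v_0(u)\le v_0(v)$ are good. Suppose also that all classes with $v_0(u)=0$ and $0<v_1(u)\le qL$ are good. Then $v$ is good on $\ell$.
\end{lemma}

\begin{proof}
Fix a rational $b\in\ell$, and use induction on the discrete quantity $v_1-bv_0>0$. Let $u$ be a proper factor of $v$ on an interval $\ell'\supseteq\ell$. Neither enlarging the interval nor passing to a factor increases $qL$. So $u$ and $v-u$ are safe on $\ell'$, and $0\le v_0(u)\le v_0(v)$. By induction, $u$ is good on $\ell'$.

By Corollary \ref{congruent}(1), the invariants of $v$ do not change modulo $\fh$ as we enlarge $\ell$ through the finitely many walls. For $L\gg0$ they lie in $\fh$ by hypothesis.
\end{proof}

\subsection{From rank $r$ to rank $r-1$}

\begin{proposition}\label{stepA}
Let $r\geq1$. If all classes of rank $0,\dots,r-1$ are good, then so are all classes of rank $r$.
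\end{proposition}

\begin{proof}
Let $v$ have rank $r$. We may assume that $\cS_\ell(v)$ is non-empty for $L\gg0$. Take $n\gg0$ and $\ell=(-n,t)$ as in Proposition \ref{emptyA}. Put $S=\cO(-n)[1]\in\cS_\ell$ and $g=v+\ch S$. The interval $\ell$ lies beyond all walls for $v$, and
\begin{equation}\label{qg}
q(g)L=t+n+O(1/n)<t+n+\kappa .
\end{equation}

We first classify the factors of $g$ on $\ell$. A factor of negative rank has rank $-1$ and slope $\mu\le-n$. By (\ref{qg}), $\mu=-n$. So $p=0$ and $\Delta=0$, and (T3) applies. In the notation of (\ref{rankminus}), $v_2(Q)=v_2(B)-n^2/2$. The Hodge index theorem gives $Q=0$ and $B\equiv\cO(-n)$ numerically. Since $X$ is simply connected, the object is $S$. All its invariants equal $\bff_{-n}$. It follows that $v$ is the only factor of rank at least $r$.

Let $u$ be a factor with $0\le v_0(u)<r$. When its interval is enlarged slightly, $s$ becomes less than $-n$. By (\ref{qg}), $(u,\ell_+)$ is safe, so $u$ is good on $\ell_+$ by Lemma \ref{up}. This includes $u=g$.

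If $u\ne g$, then $v$ is not a factor of $u$, because $u-v$ would have negative rank and so equal $\ch S$. Induction on $M(u)$ and Corollary \ref{congruent}(1) now show that $u$ is good on $\ell$.

So all proper factors of $g$ other than $v$ are good on $\ell$. The invariants of $g$ lie in $\fh$ on $\ell_+$, and vanish on $\ell_-$ by Proposition \ref{emptyA}. Corollary \ref{congruent}(2) gives $[\bff_{-n},I(v,\ell,\xi)]\in\fh$. Since $\chi(\cO(-n),v)>0$, Lemma \ref{sl2} gives $I(v,\ell,\xi)\in\fh$.
\end{proof}

\subsection{From rank zero to rank one}

\begin{proposition}\label{stepB}
If all classes of rank one are good, then so are all classes with $v_0=0$ and $v_1>0$.
\end{proposition}

\begin{proof}
We use induction on $k=v_1(v)$. For fixed $(v_1,v_2)$ we use descending lexicographic induction on $(v_3,v_4)$, over the classes whose moduli stack is non-empty for $L\gg0$. This is well-founded by Proposition \ref{bounded}.

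Take $n\gg0$ and $\ell=(s,n)$ as in Proposition \ref{emptyB}, beyond all walls for the truncated class of $v$. Put $g=v+\ch\cO(n)$. Then $q(g)L=k$, so $g$ and its factors are safe and have rank $0$ or $1$. A factor with $qL<k$ is good on $\ell$ by Lemma \ref{up}. For the same reason $g$ is good on $\ell_+$.

Let $u$ be a proper factor with $qL=k$. Then $g-u$ has $q=0$, so it has rank one, slope $n$ and $\Delta=0$. By (T3) and the Hodge index theorem, its semistable objects are ideal sheaves $\mathcal{I}_W(n)$ with $\dim W\le1$. Thus
\begin{equation}\label{W}
u=v+\ch\cO_W(n).
\end{equation}
If $W\ne\emptyset$, then $u$ has the same truncated class as $v$ and larger $(v_3,v_4)$. So it is good on $\ell$ by induction.

Thus all proper factors of $g$ other than $v$ are good on $\ell$. Proposition \ref{emptyB} and Corollary \ref{congruent}(2) give $[\be_n,I(v,\ell,\xi)]\in\fh$. Since
\[
\chi(\cO(n),v)=-kH^4n^3/6+O(n^2)<0,
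\]
Lemma \ref{sl2} gives $I(v,\ell,\xi)\in\fh$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main0}]
First let $\fh$ be generated by the $\bff_n$ and the rank one classes $z_\alpha$, which include the $\be_n$. A rank one class has no proper factors for $L\gg0$, so it is good. By Propositions \ref{stepB} and \ref{stepA}, all classes of three-dimensional sheaves and all classes of positive rank are good. By Corollary \ref{congruent}(3), their invariants $z_v$ lie in $\fh$.

Next let $\fh$ be generated by the $\be_n$, the $\bff_n$ and the classes $z_w$ of three-dimensional sheaves. All rank zero classes are good, by Corollary \ref{congruent}(3) and induction on $v_1$. Proposition \ref{stepA} and Corollary \ref{congruent}(3) then give $z_v\in\fh$ in every positive rank.

It remains to prove universality. For a given $v$, the argument uses finitely many identities. They are the instances of Theorem \ref{wc}, formulas (\ref{inversion}) and (\ref{JS}), identifications of moduli spaces up to flag bundles, and the two vanishing results. Their coefficients depend only on Chern characters, Euler pairings and parameters.

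Given $X_1,\dots,X_j$ with the same numerical data, we run the argument on all of them at once. In the definition of a factor, we allow $u$ and $v-u$ to be sums of classes of $\ell$-semistable objects on any of the $X_i$. The upper bounds of Proposition \ref{bounded} hold for such sums. So there are still finitely many factors, and the classifications above are unchanged. A term whose moduli space is empty on some $X_i$ contributes zero there.

The integers $n,m,m_0,m_1,a_0$ only need to be sufficiently large or divisible, and the parameters only need to be generic. We can therefore make the same choices for all $X_i$, and we obtain the same Lie polynomial.
\end{proof}

\section{A computational example}

The first step of the recursion has a closed form. We write $pt$ for the Chern character of a point.

\begin{proposition}
Let $v_0(v)=0$, and let $v_1(v)$ be the least value of $v_1$ on a non-zero effective divisor. For $n\gg0$,
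\[
z_{v+\ch\cO(n)}=\pm\sum_{m\geq0}\big[z_{\ch\cO(n)-m\cdot pt}\,,\ z_{v+m\cdot pt}\big].
\]
The sum is finite. The left side is the class of a Hilbert scheme of surfaces, and the first entry of each bracket is the class of $\mathrm{Hilb}^m(X)$.
\end{proposition}

\begin{proof}
Use the notation of Proposition \ref{stepB}. A wall for $g$ beyond $\ell$ would have a rank zero factor with $v_1<k$. By (T1) this is a torsion sheaf, which contradicts the choice of $k$. So the invariants of $g$ on $\ell_+$ equal $z_g$. For the same reason, all decompositions on $\ell$ have the form (\ref{W}), and neither summand has a proper factor.

By Proposition \ref{bounded}, the degree of the one-dimensional part of $W$ is bounded, and $\chi(\cO_W)$ is bounded below. If this degree were positive, $v_4(u)$ would tend to infinity with $n$, which the same proposition forbids. So $W$ is zero-dimensional, of bounded length. Now sum Theorem \ref{wc} over all types, and use Proposition \ref{emptyB}.
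\end{proof}

For instance, let $X$ be a sextic and $v=\ch\cO_D$ for a hyperplane section $D$. Only $m=0$ contributes, and the formula reads $z_g=\pm[\be_n,z_v]$. Here $z_v$ is the class of $|H|=\mathbb{P}^5$. The Hilbert scheme is the projective bundle over $|H|$ that parametrizes complete intersections of type $(1,n+1)$.

\end{document}
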